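\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofsketch}{\begin{proof}[Proof sketch]}{\end{proof}}
\newcommand\myparagraph[1]{\par\medskip\noindent\textbf{#1}.}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\conv{conv}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\title{Two Matrices for Every Machine:\\ Stability of Switched Linear Systems Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

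\begin{document}
\maketitle

\begin{abstract}
We construct, for each Turing machine, two rational matrices, of a size that does not depend on the machine, such that the continuous-time linear system switching arbitrarily between them is exponentially stable if and only if the machine halts.
Stability of switched linear systems is therefore undecidable, already for positive systems with one time-varying gain whose frozen dynamics are all stable. To our knowledge, the best previous lower bound was NP-hardness.
A second construction treats systems in which the Euclidean norm never increases. It shows that the stability margins of rational systems with time-varying parameters are exactly the positive lower semicomputable reals, so that one fixed system has a noncomputable critical gain.
Both constructions turn the violation of a polynomial equation into a loss, and the only signals that avoid decay are those that carry out a computation.
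We deduce that no computable function bounds the degree of a common Lyapunov function, the decay time or the number of Euler steps needed per unit of time, and that observability of a bilinear system for all inputs is undecidable.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A finite set $\cA$ of real square matrices, which we call a family, defines the switched linear system
\begin{equation}\label{eq:switched}
 \dot x=A(t)\,x,\qquad A(t)\in\cA,
\end{equation}
in which an adversary picks the mode $A(t)$ at every instant. The family is stable when all solutions decay, whatever the adversary does. For one mode, the Routh--Hurwitz test settles the matter. For two modes, eigenvalues no longer suffice. Every convex combination of
$\left(\begin{smallmatrix}-1&4\\0&-1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}-1&0\\-4&-1\end{smallmatrix}\right)$
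is Hurwitz, that is, has its spectrum in the open left half-plane. Yet running each of the two for one unit of time gives a product with the eigenvalue $-(7+4\sqrt3)/e^2<-1$.
Finding conditions for stability under arbitrary switching is the first of the basic problems listed by Liberzon and Morse~\cite{LM}, and it has a large literature~\cite{Survey}. We prove that no algorithm decides it.

Our starting point is the work of Bournez~\cite{Bournez}, who compiles a decider into a polynomial field whose flow and Euler schemes all compute correctly under a small measurable forcing. He obtains a PSPACE-complete safety problem, whose polynomial certificates cannot all be short unless $\mathrm{NP}=\mathrm{PSPACE}$. In his construction the nonlinearity computes, and the disturbance has to be withstood. We exchange the two roles. Our field is linear, and the measurable disturbance, which now multiplies the state, does the computing. The resulting lower bounds on certificates and on Euler steps are unconditional.

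\myparagraph{Why undecidability requires a construction}
The usual simulations of machines by hybrid systems rely on guards: the state decides which mode applies. System~\eqref{eq:switched} has no guards, and the adversary may ignore any program that we have in mind. We can only make every departure from the program cost something. The costs must balance exactly. A correct infinite computation has to lose nothing, and no incorrect behavior may gain anything, since the decay that separates the two answers admits no computable lower bound.

\myparagraph{An undecidability theorem for two modes}
A matrix is \emph{Metzler} if its off-diagonal entries are nonnegative. Such matrices generate the linear flows that preserve the positive orthant. We call a family \emph{marginal} if its solutions are uniformly bounded but one of them stays away from zero (Definition~\ref{def:stable}).

\begin{theorem}[Two modes in fixed dimension]\label{thm:pair}
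There are an integer $n$ and an algorithm that maps every Turing machine $M$ to two Metzler matrices $M_+,M_-\in\Q^{n\times n}$ with the following properties.
\begin{enumerate}
\item If $M$ halts on the empty tape, then $\{M_+,M_-\}$ is exponentially stable, uniformly over all switching.
\item Otherwise $\{M_+,M_-\}$ is marginal.
\item In both cases, every convex combination of $M_+$ and $M_-$ is Hurwitz.
\end{enumerate}
Stability of pairs of rational $n\times n$ matrices is therefore $\Sigma^0_1$-complete.
\end{theorem}
\begin{proofsketch}
Fast switching between two modes produces an arbitrary bounded scalar function. We filter this function, store the monomials of the filter as linear coordinates, and let a weight decay at a rate given by a nonnegative polynomial $P$ in them. The weight survives exactly along the bounded solutions of a scalar differential equation $P(y,y',\dots)=0$. We then write one such equation whose solutions are trains of pulses, with amplitudes that spell an infinite computation. The proof is completed in Section~\ref{sec:completion}.
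\end{proofsketch}

\myparagraph{A stability margin that cannot be computed}
In robust control one usually asks for the largest uncertainty that a system tolerates. Given rational matrices $A_0,\dots,A_p$, with $A_0$ Hurwitz, the \emph{critical gain} is the supremum of the $\kappa$ for which
\begin{equation}\label{eq:gain}
 \dot x=\Bigl(A_0+\sum_{j=1}^p u_j(t)A_j\Bigr)x,\qquad |u_j(t)|\le\kappa,
\end{equation}
is stable. If the $u_j$ were unknown constants, a finite margin would be an algebraic number, by quantifier elimination. A real number is \emph{lower semicomputable} if it is the supremum of a computable sequence of rationals.

\begin{theorem}[Critical gains]\label{thm:gain}
The finite critical gains of rational systems~\eqref{eq:gain} are exactly the positive lower semicomputable reals. Each such number $\Omega$ is attained with $A_0+A_0^\top\preceq0$ and $A_1,\dots,A_p$ skew-symmetric. The system is then stable for $\kappa<\Omega$, and has a periodic solution of constant nonzero norm for $\kappa\ge\Omega$.
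\end{theorem}
\begin{proofsketch}
A solution of constant norm has to satisfy a system of polynomial differential equations. These equations force an entire infinite computation to take place within each period of a clock, on geometrically shrinking scales. The computation is blocked unless one of the inputs is at least $\Omega$. See Section~\ref{sec:dissipative}.
\end{proofsketch}

For instance, $\Omega$ can be Chaitin's halting probability.

\myparagraph{Contributions}
\begin{itemize}
\item Theorem~\ref{thm:pair} gives undecidability with the least possible number of modes, in a fixed dimension and for positive systems.
\item Theorem~\ref{thm:dissipative} gives undecidability when $|x|^2$ is known to be a common weak Lyapunov function, and Theorem~\ref{thm:gain} identifies the possible stability margins.
\item Corollaries~\ref{cor:bounds}--\ref{cor:observability} draw the consequences for certificates, Euler schemes, boundedness and observability.
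\end{itemize}

\myparagraph{Comparison with prior results}
The closest lower bound is that of Gurvits and Olshevsky~\cite{GO}, who prove NP-hardness when the dimension and the number of modes both grow. The earlier undecidability results that we know concern discrete time, state-dependent switching or nonlinear fields. Table~\ref{tab:prior} lists them, and Section~\ref{sec:related} gives the details and the origin of our tools.

\begin{table}[t]
\centering\footnotesize
\begin{tabularx}{\linewidth}{@{}>{\raggedright\arraybackslash}p{4.2cm}>{\raggedright\arraybackslash}X>{\raggedright\arraybackslash}X@{}}
\toprule
Prior result & Systems & Conclusion\\
\midrule
Boscain~\cite{Boscain}; Balde, Boscain and Mason~\cite{BBM} & two linear modes in the plane, continuous time & explicit criterion for stability\\
Gurvits and Olshevsky~\cite{GO} & many dissipative linear modes, continuous time & stability is NP-hard\\
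Blondel and Tsitsiklis~\cite{BT}; Blondel and Canterini~\cite{BC} & linear modes, discrete time & boundedness is undecidable\\
Blondel et al.~\cite{BBKPT} & piecewise affine maps, mode chosen by the state & stability is undecidable\\
Korda~\cite{Korda}; Shevchenko, Liu and Liu~\cite{SLL} & nonlinear polynomial fields & stability is undecidable\\
Bournez~\cite{Bournez} & a nonlinear polynomial field with forcing & a robust safety family is PSPACE-complete\\
This paper & two linear modes in fixed dimension, continuous time & stability and boundedness are undecidable\\
\bottomrule
\end{tabularx}
\caption{What is known about deciding stability and related properties.}\label{tab:prior}
\end{table}

\myparagraph{Scope}
The dimension $n$ is very large, and we have not computed it. Our results concern continuous time. They do not settle whether one can decide that the joint spectral radius of finitely many matrices is less than one, nor the case of two modes whose difference has rank one.

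\myparagraph{Organization}
Section~\ref{sec:model} fixes the definitions and states the result on dissipative families. Section~\ref{sec:architecture} isolates the three propositions on which everything rests. Section~\ref{sec:related} discusses earlier work, and Section~\ref{sec:consequences} derives the corollaries. The two constructions occupy Sections~\ref{sec:compiler} and~\ref{sec:dissipative}, and Section~\ref{sec:discussion} lists open questions.

\section{Model and main results}\label{sec:model}

\subsection{Preliminaries: signals and stability}

A \emph{signal} is a measurable map $A:[0,\infty)\to\conv\cA$. A \emph{switching signal} takes its values in $\cA$ and is piecewise constant, with finitely many jumps in each bounded interval. We write $\Phi(t,s)$ for the transition matrix of $\dot x=A(t)x$. Norms are Euclidean unless indicated otherwise.

\begin{definition}[Stable and marginal families]\label{def:stable}
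A family is \emph{stable} if there are $C,\gamma>0$ such that $\|\Phi(t,0)\|\le Ce^{-\gamma t}$ for all signals and all $t\ge0$. The supremum $\gamma(\cA)$ of these $\gamma$ is its \emph{decay rate}. A family is \emph{marginal} if $\|\Phi(t,0)\|$ is bounded uniformly in the signal and in $t$, and some signal has a solution with $\inf_t|x(t)|>0$.
\end{definition}

Every family that we construct is either stable or marginal. By the next lemma, our results therefore apply to every notion of stability lying between Definition~\ref{def:stable} and mere convergence to zero under each switching signal. The two lemmas of this subsection are standard, and we include short proofs.

\begin{lemma}[Compactness and relaxation]\label{lem:relax}
On a bounded interval, the signals form a weak-$*$ sequentially compact set in which the switching signals are dense, and weak-$*$ convergence of signals implies uniform convergence of transition matrices. A marginal family has a switching signal with a solution bounded away from zero.
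\end{lemma}
\begin{proof}
Compactness is the Banach--Alaoglu theorem. For density, cut the interval into short cells, and divide each cell among the modes so as to reproduce the average of the signal. Transition matrices are equi-Lipschitz. Any uniform limit of them solves the limiting integral equation, whose solution is unique.

Now let $x$ be a solution with $|x(t)|\ge c>0$, and let $C$ bound all transition matrices. Choose a switching signal, with transition matrix $\widetilde\Phi$, such that $|\widetilde\Phi(j+1,j)x(j)-x(j+1)|\le c\,2^{-j-2}/C$ for all $j\ge0$. Telescoping gives $|\widetilde\Phi(j,0)x(0)-x(j)|\le c/2$. The new solution thus has norm at least $c/2$ at integer times, and at least $c/(2C)$ at all times.
\end{proof}

\begin{lemma}[Euler steps and the flow]\label{lem:euler}
A family is stable if and only if there are a rational $\eta>0$ and an integer $k$ such that every product of $k$ matrices $I+\eta A$, with $A\in\cA$, has norm less than one. In particular, the set of stable rational families is computably enumerable.
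\end{lemma}
\begin{proof}
If the family is stable, take an integer $T$ with $\|\Phi(T,0)\|\le1/2$ for all signals, and put $\eta=T/k$. A product of $k$ factors $I+\eta A$ differs by $O(1/k)$ from the corresponding product of factors $e^{\eta A}$, so a large $k$ works.

Conversely, products $\Pi_j$ of $j$ factors then have norm $O(\varrho^j)$ for some $\varrho<1$. The norm $N(x)=\sup_j\max_{\Pi_j}\varrho^{-j}|\Pi_jx|$ satisfies $N(x+\eta Ax)\le\varrho N(x)$. By convexity, $N(x+\eta'Ax)\le(1-(1-\varrho)\eta'/\eta)N(x)$ for $0<\eta'\le\eta$ and $A\in\conv\cA$. Letting $\eta'\to0$ shows that $N$ decays at rate at least $(1-\varrho)/\eta$ along every solution.
\end{proof}

We define the \emph{Euler threshold} $\eta_*(\cA)$ as the supremum of the $\eta$ for which all products of the matrices $I+\eta A$ are bounded. It is positive for a stable family, and by convexity the products are bounded for every $\eta<\eta_*(\cA)$.

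\subsection{Dissipative families}

A family is \emph{dissipative} if $A+A^\top\preceq0$ for each of its modes, so that $|x(t)|$ never increases. A subset of $\R$ is \emph{effectively open} if it is the union of a computably enumerable set of open intervals with rational endpoints.

\begin{theorem}[Dissipative families]\label{thm:dissipative}
For every effectively open set $O$ there are rational matrices $B_1,\dots,B_m,B$ with the following properties. For each $\alpha\in[1,2]$, the family $\cA_\alpha=\{B_i+\alpha B:1\le i\le m\}$ is dissipative, and its convex hull consists of Hurwitz matrices. If $\alpha\in O$, then $\cA_\alpha$ is stable, and $\sup\|\Phi(10,0)\|<1$ over all signals. If $\alpha\notin O$, then $\cA_\alpha$ is marginal, and this supremum equals one.

For a suitable $O$, deciding the stability of $\cA_\alpha$ for rational $\alpha$ is $\Sigma_1^0$-complete.
\end{theorem}
\begin{proofsketch}
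We use the construction behind Theorem~\ref{thm:gain} and freeze one input at the value $\alpha$. The computation enumerates the intervals of $O$ and is blocked when one of them contains $\alpha$. See Section~\ref{sec:dissipative}.
\end{proofsketch}

\section{Proof architecture}\label{sec:architecture}

\subsection{The interface for two modes}

Let $P$ be a polynomial in $d$ variables. A \emph{bounded solution} of $P$ is a function $y$ on $[0,\infty)$, with $y^{(d-1)}$ Lipschitz and $y,y',\dots,y^{(d)}$ bounded, such that
\begin{equation}\label{eq:scalar}
 P\bigl(y,y',\dots,y^{(d-1)}\bigr)=0
\end{equation}
at all times. It is \emph{$V$-bounded} if these $d+1$ functions are bounded by $V$ in absolute value. Solutions need not be analytic, and this freedom is essential.

\begin{proposition}[From an equation to a pair]\label{prop:pair}
Given a rational polynomial $P\ge0$ in $d$ variables, of degree at most $D$, and a rational $V>0$, one can compute two rational Metzler matrices, of a size depending only on $d$ and $D$, with the following properties. The pair is stable if $P$ has no bounded solution, and marginal if $P$ has a $V$-bounded solution. If $P(c,0,\dots,0)>0$ for all $c\in\R$, then all convex combinations of the pair are Hurwitz.
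\end{proposition}

The second step places a discrete system inside an equation~\eqref{eq:scalar}. Let $Q$ be a polynomial on $\R^e\times\R^e$. A \emph{path} of $Q$ is an infinite sequence $\xi_0,\xi_1,\dots$ in $\R^e$ with $Q(\xi_j,\xi_{j+1})=0$ for all $j$.

\begin{proposition}[From a relation to an equation]\label{prop:scalar}
Given a rational polynomial $Q$ on $\R^e\times\R^e$, with $e\ge2$, one can compute a rational polynomial $P\ge0$ and a rational $V>0$ with the following properties.
\begin{enumerate}
\item If $Q$ has a path in $[-1,1]^e$, then $P$ has a $V$-bounded solution.
\item If $P$ has a bounded solution, then $Q$ has a path.
\item $P(c,0,\dots,0)>0$ for all $c\in\R$.
\end{enumerate}
The number of variables of $P$ depends only on $e$, and its degree is bounded in terms of $e$ and $\deg Q$.
\end{proposition}

\subsection{The interface for dissipative families}

\begin{proposition}[Solutions without loss]\label{prop:lossless}
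For every effectively open set $O$ there are rational matrices $A_0,\dots,A_p$, where $A_1,\dots,A_p$ are skew-symmetric and $A_0+A_0^\top=\operatorname{diag}(0,-2I)$, such that $\dot X=(A_0+\sum_ju_jA_j)X$ has the following properties.
\begin{enumerate}
\item For each $\alpha\in[1,2]\setminus O$, some measurable input with $u_1\equiv\alpha$ and $|u_j|\le1$ for $j\ge2$ has a periodic solution of constant nonzero norm.
\item If a bounded measurable input has a solution of constant nonzero norm on $[0,10]$, then $u_1$ is almost everywhere on $[0,10]$ equal to a constant in $[1,2]\setminus O$.
\item The matrix $A_0+\sum_ju_jA_j$ is Hurwitz for every constant $u\in\R^p$.
\end{enumerate}
\end{proposition}

\subsection{Why the costs balance: the two mechanisms}

\myparagraph{Contraction restores the monomials}
Monomials of the state of a linear filter satisfy a bilinear system, so a polynomial cost can be read by a linear functional. The difficulty is that the adversary also chooses the initial state, which need not be a vector of monomials. On other vectors the functional may be negative, and the adversary gains. The loss itself creates such discrepancies, because it lowers the weight and leaves the other coordinates unchanged. We make the filter contractive and the loss slow. Each discrepancy then dies out before it can repay more than a fraction of the loss that caused it. This is inequality~\eqref{eq:lyapunov} below.

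\myparagraph{A polynomial has few zeros}
With two modes there is only one unknown function, which must carry the data, the guesses and the clock. We keep the data in its first $k$ Taylor coefficients and modify them by pulses. In suitable coordinates, each pulse shifts a window of $k$ numbers and appends a new one. Our equations check the window during a pulse, but they say nothing during a pause. A pause translates the argument of a polynomial of degree $k$ whose values form the window. We fill three quarters of every valid window with zeros. A pause of nonintegral or excessive length would then give this polynomial more than $k$ zeros.

\myparagraph{The dissipative variant}
With many inputs no multiplexing is needed. An input can be tied to a coordinate by a constraint that is linear in the state, and a skew-symmetric coupling sends any violation to a damped coordinate. A clock then imposes the initial configuration once per period, and the whole computation runs before the clock has turned by half.

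\section{Related work and comparison}\label{sec:related}

\myparagraph{Stability under arbitrary switching}
Stable families have polyhedral and polynomial common Lyapunov functions~\cite{MP,MBC}, and planar pairs are completely classified~\cite{Boscain,BBM}. For positive systems, Hurwitz convex combinations suffice in the plane but not in higher dimension~\cite{GSM,FMC}. By Theorem~\ref{thm:pair}, no computable criterion can replace that one. The hardness theorem of Gurvits and Olshevsky~\cite{GO} concerns dissipative families, and Theorem~\ref{thm:dissipative} turns it into undecidability at a fixed size.

Given a common weak quadratic Lyapunov function, stability is known to be tied to the observability of a bilinear system; see Balde, Jouan and Naciri~\cite{BJN}. Section~\ref{sec:dissipative} uses this principle in reverse, and builds systems whose unobservable motions are computations.

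\myparagraph{Discrete time}
Blondel and Tsitsiklis~\cite{BT} prove that boundedness of the products of two matrices is undecidable, as is the inequality $\rho\le1$ for the joint spectral radius. Blondel and Canterini~\cite{BC} fix the dimension. Discrete-time stability is the strict inequality $\rho<1$, whose decidability is a well-known open question~\cite{Jungers}. The two problems are of opposite logical types: $\rho>1$ and $\rho<1$ are both certified by finite computations, so the first result concerns the existence of a finite word that gains. For stability, a nonhalting machine must give an infinite signal that loses nothing.

\myparagraph{Guards and nonlinear fields}
Blondel, Bournez, Koiran, Papadimitriou and Tsitsiklis~\cite{BBKPT} derive the undecidability of stability for piecewise affine maps from Hooper's theorem on immortality~\cite{Hooper}. We borrow this use of immortality, and the affine coding of stacks that goes back to Moore~\cite{Moore}. Korda~\cite{Korda} has recently proved that Lyapunov stability of polynomial fields is undecidable. Shevchenko, Liu and Liu~\cite{SLL} do the same for global asymptotic stability of homogeneous fields. We do not use these two results, in which the nonlinearity of the field is the source of the difficulty.

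\myparagraph{Limits of certificates}
It is known that the degree of a common polynomial Lyapunov function cannot be bounded in terms of the dimension alone~\cite{MBC,AJ}. Bournez~\cite{Bournez} obtains conditional bounds for safety certificates by observing that small certificates would give fast algorithms. Corollary~\ref{cor:bounds} follows the same route from undecidability. It excludes every computable bound, even one that depends on the bit length of the entries.

\myparagraph{Origin of the tools}
Passing to monomials is Carleman's bilinearization; see~\cite{Brockett}. Gluing flat pulses into solutions of one algebraic differential equation is the idea of Rubel~\cite{Rubel}, and our first equation for the pulses is Duffin's~\cite{Duffin}. Their solutions are unconstrained from one pulse to the next, whereas ours must remember and obey a program. Infinite computations in finite time were studied for piecewise constant fields by Asarin and Maler~\cite{AM}.

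\section{Consequences for verification and implementation}\label{sec:consequences}

\subsection{Certificates, decay rates and Euler steps}

A common polynomial Lyapunov function is a homogeneous polynomial $L$ with $L(x)>0$ and $\nabla L(x)\cdot Ax<0$ for all $x\ne0$ and $A\in\cA$. A family has one if and only if it is stable~\cite{MBC}.

\begin{corollary}[No computable bounds]\label{cor:bounds}
Let $n$ be as in Theorem~\ref{thm:pair}. No computable function of the bit length of $\cA$ is an upper bound for any of the following.
\begin{enumerate}
\item The least degree of a common polynomial Lyapunov function, over stable rational pairs of size $n$.
\item The decay time $1/\gamma(\cA)$, over the same pairs.
\item The quantity $1/\eta_*(\cA)$, over stable rational families of four matrices of size $2n$.
\end{enumerate}
\end{corollary}
\begin{proof}
We show that each bound would decide stability for the pairs of Theorem~\ref{thm:pair}. For the first one, the existence of a Lyapunov function of a given degree is a first-order sentence over the reals, and is decidable.

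For the second, consider a marginal pair, with a switching signal and a solution $x$ as in Lemma~\ref{lem:relax}. Since $x$ is bounded, for each $\delta>0$ there are integers $t<t'$ with $|x(t')-x(t)|\le\delta$. The matrix $\Phi=\Phi(t',t)$ is bounded independently of $\delta$, and $x(t)$ is bounded away from zero, so $\det(\Phi-I)=O(\delta)$. Thus $\Phi$ has an eigenvalue that tends to $1$ with $\delta$. By continuity, for every $g>0$ some finite switching sequence with rational durations, of total length $\tau$, has spectral radius greater than $e^{-g\tau}$. No such sequence exists if $\gamma(\cA)\ge g$. Given a computable lower bound $g$, we search in parallel for such a sequence and for the certificate of Lemma~\ref{lem:euler}. Exactly one search succeeds.

For the third, regard $\{A\pm iI:A\in\cA\}$ as a real family of size $2n$. The added terms only multiply solutions by a phase, so this family is stable exactly when $\cA$ is. If $\eta$ is below its Euler threshold, taking the supremum over all products gives a complex norm $N$ with $N(x+\eta Ax\pm i\eta x)\le N(x)$. Let $N(x)=1$, and let $\ell$ be a complex functional of dual norm one with $\ell(x)=1$. Then $|1+\eta\ell(Ax)\pm i\eta|\le1$. Averaging the two squares gives $|1+\eta\ell(Ax)|^2+\eta^2\le1$, whence $\Re\ell(Ax)\le-\eta/2$. Along a solution, the derivative of $N(x(t))$ equals $\Re\ell(\dot x)$ almost everywhere, with $\ell$ norming $x(t)$. Hence $\gamma(\cA)\ge\eta/2$, and we are reduced to the second item.
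\end{proof}

The fields of~\cite{Bournez} are designed to behave correctly for every Euler step up to one. For a prescribed stable family, a safe step always exists, but it cannot be chosen from the size of the input.

\subsection{Boundedness and observability}

\begin{corollary}[Boundedness]\label{cor:bounded}
For pairs of rational Metzler matrices of size $2n$, it is undecidable whether all solutions are bounded. This remains so under the promise that the pair is either stable or has an unbounded solution for some switching signal.
\end{corollary}
\begin{proof}
Replace each matrix $A$ of Theorem~\ref{thm:pair} by $\left(\begin{smallmatrix}A&I\\0&A\end{smallmatrix}\right)$. The transition matrix becomes $\left(\begin{smallmatrix}\Phi&t\Phi\\0&\Phi\end{smallmatrix}\right)$, with $\Phi=\Phi(t,0)$. Stability is preserved, and a solution bounded away from zero gives one that grows linearly.
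\end{proof}

\begin{corollary}[Observability for all inputs]\label{cor:observability}
Consider rational bilinear systems $\dot X=(F_0+\sum_ju_jF_j)X$ with output $HX$. For some fixed size, it is undecidable whether, for every bounded measurable input, the output on $[0,10]$ determines $X(0)$.
\end{corollary}
\begin{proof}
In Proposition~\ref{prop:lossless}, fix $u_1=\alpha$ and let $H$ project on the damped coordinates. Then $\frac{d}{dt}|X|^2=-2|HX|^2$. A nonzero solution with zero output on $[0,10]$ exists for some input exactly when $\alpha\notin O$. Take $O$ as in the last assertion of Theorem~\ref{thm:dissipative}.
\end{proof}

\section{The two-mode compiler}\label{sec:compiler}

\subsection{A transition relation of fixed size}

A configuration of a one-tape Turing machine consists of a state and an arbitrary two-sided infinite tape, with the head at the origin. It is \emph{immortal} if the machine never halts from it. We use the following theorem of Hooper~\cite{Hooper}; see also~\cite{KO}. \emph{From a Turing machine $M$ one can compute a one-tape machine $M'$ that has an immortal configuration if and only if $M$ does not halt on the empty tape.}

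\begin{lemma}[Normal form for the source machine]\label{lem:relation}
There are integers $e\ge2$ and $D_0$, and an algorithm that maps $M$ to a rational polynomial $Q$ on $\R^e\times\R^e$ of degree at most $D_0$, such that $Q$ has no path if $M$ halts on the empty tape, and has a path in $[0,1]^e$ otherwise.
\end{lemma}
\begin{proof}
Add states and symbols to $M'$, on which it halts, so that its states and its symbols are all the binary words of some length $\ell$. An immortal run never reads a new symbol, so this does not affect the existence of an immortal configuration. Let $w$ be a self-delimiting binary description of $\ell$ and of the transition table.

We fix once and for all a deterministic interpreter $U$ with finitely many stacks, each holding an infinite binary word. Two stacks hold the two halves of the tape, a third has the state on top, and the others are scratch space. Besides pushing a bit, and popping a bit and branching on it, $U$ has one instruction \textsc{load}, which replaces the first scratch stack by $w0^\infty$. After \textsc{load}, it looks up and performs one step of $M'$ and returns to \textsc{load}, or it stops if $M'$ halts. It never pops a scratch bit that has not been written in the current round. A round therefore takes at most $N$ instructions, with $N$ computable from $w$.

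We code a word $b_1b_2\cdots$ by $\sum_i2b_i4^{-i}$. Pushing $b$ is the equation $x'=(2b+x)/4$, popping $b$ is $x=(2b+x')/4$, and \textsc{load} sets $x'$ to a rational constant. A point $\xi$ has a coordinate for each stack, one for the current instruction (a rational label in $[0,1]$), and a timer. The timer is set to $0$ by \textsc{load} and increased by $1/N$ by every other instruction. Each stack or timer coordinate $x$ has a companion coordinate $h_x$. Each of the finitely many transitions of $U$ is now a system of affine equations in $(\xi,\xi')$. We let $Q$ be the product, over the transitions, of the sums of squares of these equations, plus the sum of $(x(1-x)-h_x^2)^2$ over the stack and timer coordinates of $\xi$ and $\xi'$. Only the coefficients of $Q$ depend on $M$.

An immortal configuration of $M'$ gives a path in $[0,1]^e$. Conversely, along any path the stack and timer coordinates lie in $[0,1]$. Decode $x\in[0,1]$ as follows: if $4x-2b\in[0,1]$ for a bit $b$, which is then unique, its word is $b$ followed by the word of $4x-2b$; otherwise its word is $0^\infty$. This decoding respects the three kinds of instructions, so the path gives an infinite run of $U$. Because of the timer, this run executes \textsc{load}. From then on it simulates an infinite run of $M'$.
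\end{proof}

\subsection{Windows and pulses}\label{sec:windows}

In this subsection and the next we prove Proposition~\ref{prop:scalar}. Put
\[
 L=8e,\qquad k=8L,\qquad d=k+4.
\]

\myparagraph{Valid windows}
The \emph{block} of $\xi\in\R^e$ is the word of length $L$ that carries the coordinates of $\xi$ at the positions $0,8,\dots,L-8$, the number $1$ at the positions $3$ and $4$, and $0$ at all other positions. These last positions are the \emph{zero slots}. There are $7e-2\ge3L/4$ of them. A \emph{window} is a vector $w\in\R^k$, read as a word. It is \emph{valid} if, for one of the $L$ possible phases, it is a factor of a concatenation of blocks, and $Q$ vanishes on every two consecutive blocks that it contains entirely. Valid windows have three properties.
\begin{itemize}
\item Any $L$ consecutive entries include at least $3L/4$ zeros.
\item Adjacent nonzero entries occur only at the positions $3,4$ of a block. Hence any $L+1$ consecutive entries determine the phase.
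\item They form the real zero set of a rational polynomial $R$, a product over the phases of sums of squares.
\end{itemize}
We also use the polynomial $R_0(w)$, the product over the phases of the sum of the $w_i^2$ over the zero slots. It is homogeneous, vanishes on valid windows, and is positive at $\mathbf1=(1,\dots,1)$.

\myparagraph{The window of a function}
For a function $y$ as in~\eqref{eq:scalar}, set
\[
 g=1-y^{(k)},\qquad X(t)=\bigl(y(t),\dots,y^{(k-1)}(t)\bigr),\qquad
 Y_t(\sigma)=\sum_{i<k}y^{(i)}(t)\frac{\sigma^i}{i!}+\frac{\sigma^k}{k!}.
\]
The derivative of $Y_t(\sigma-t)$ with respect to $t$ is $-g(t)(\sigma-t)^{k-1}/(k-1)!$. Therefore
\begin{equation}\label{eq:taylor}
 Y_{t+\delta}(\sigma-\delta)=Y_t(\sigma)-\int_0^\delta g(t+\tau)\frac{(\sigma-\tau)^{k-1}}{(k-1)!}\,d\tau .
\end{equation}
A \emph{pause} is an interval on which $g=0$. A \emph{pulse} of amplitude $a$ is an interval $[t,t+1]$ on which $g(t+\tau)=a\,h(\tau)$, where
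\[
 h(\tau)=630\,\tau^4(1-\tau)^4,\qquad\int_0^1h=1.
\]
The polynomial $H(\sigma)=\int_0^1h(\tau)(\sigma-\tau)^{k-1}\,d\tau/(k-1)!$ has degree $k-1$ and leading coefficient $1/(k-1)!$. Its derivatives form a basis of the polynomials of lower degree. So there is an operator $T=1+c_1\partial_\sigma+\dots+c_{k-1}\partial_\sigma^{k-1}$, with rational coefficients, such that
\[
 TH(\sigma)=\frac{(\sigma-1)(\sigma-2)\cdots(\sigma-k+1)}{(k-1)!}.
\]
We put $S_t=TY_t$, a polynomial of degree exactly $k$, and define the window at time $t$ as
\[
 W(t)=\bigl(S_t(0),\dots,S_t(k-1)\bigr).
\]

\begin{lemma}[Shift register]\label{lem:shift}
There are an invertible rational matrix $\Lambda$, with $\Lambda(1,0,\dots,0)^\top=\mathbf1$, and a rational vector $w_0$, such that $W(t)=\Lambda X(t)+w_0$. Across a pause of length $\delta$, we have $S_{t+\delta}(\sigma)=S_t(\sigma+\delta)$. Across a pulse of amplitude $a$, we have
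\[
 W(t+1)=\bigl(S_t(1),\dots,S_t(k-1),\,S_t(k)-a\bigr).
\]
\end{lemma}
\begin{proof}
The operator $T$ permutes the polynomials with leading term $\sigma^k/k!$, and such a polynomial is determined by $k$ values. Also $T1=1$. This proves the first assertion. The others follow by applying $T$, which commutes with translations, to~\eqref{eq:taylor}, since $TH$ vanishes at $1,\dots,k-1$ and equals $1$ at $k$.
\end{proof}

\subsection{The scalar equation}

\myparagraph{Reading a pulse from its jet}
Where $g\ne0$, put $f=|g|^{1/4}$ and $\lambda_j=f^{(j)}/f$ for $j=1,2,3$. Since $\lambda_1=g'/(4g)$ and $\lambda_{j+1}=\lambda_j'+\lambda_1\lambda_j$, these are rational polynomials in $g',g'',g'''$ and $1/g$. Define
\[
 r_+=-\frac{\lambda_1}2-\frac{\lambda_2}4,\qquad r_-=-\frac{\lambda_1}2+\frac{\lambda_2}4,
\]
and, for $0\le i<k$,
\begin{equation}\label{eq:Xi}
 \Xi_i=\sum_{j=0}^{k-i-1}\frac{y^{(i+j)}}{j!}\,r_+^{k-j}
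 +r_+^i\left(\frac1{(k-i)!}-\frac{g}{(k-i-1)!}\int_0^1(1-x)^{k-i+3}(1-x-xr_-)^4\,dx\right).
\end{equation}
The vector $\widehat W=\Lambda\Xi+r_+^kw_0$ is a rational polynomial in $y,\dots,y^{(d-1)}$ and $1/g$.

\begin{lemma}[Prediction of the next window]\label{lem:predict}
Inside a pulse $[t_0,t_0+1]$ of nonzero amplitude, $r_+\ne0$ and $\widehat W=r_+^k\,W(t_0+1)$. For a constant function $y$, we have $g=1$, and $\widehat W$ is a nonzero multiple of $\mathbf1$.
\end{lemma}
\begin{proof}
At time $t=t_0+\tau$, the function $f$ is proportional to $\tau(1-\tau)$. So $\lambda_1=1/\tau-1/(1-\tau)$ and $\lambda_2=-2/(\tau(1-\tau))$, which gives $r_+=1/(1-\tau)$ and $r_-=-1/\tau$. The time remaining in the pulse is $s=1/r_+$, and for $0\le x\le1$,
\[
 g(t+sx)=g(t)\,(1-x)^4(1-x-xr_-)^4 .
\]
Taylor's formula for $y^{(i)}(t+s)$, with integral remainder and $y^{(k)}=1-g$, now reads $\Xi_i=r_+^k\,y^{(i)}(t_0+1)$. This proves the first assertion.

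If $y$ is constant, then $g=1$ and $r_\pm=0$. Formula~\eqref{eq:Xi} gives $\Xi_i=0$ for $i\ge1$, and
$\Xi_0=\bigl(\frac1k-\frac1{k+8}\bigr)/(k-1)!\ne0$. Hence $\widehat W=\Xi_0\mathbf1$.
\end{proof}

Let $R^{\mathrm h}(w,\varrho)=\varrho^{\deg R}R(w/\varrho)$ be the homogenization of $R$. We consider the four equations
\begin{equation}\label{eq:four}
 \lambda_3=0,\qquad 4(\lambda_1^2-2\lambda_2)=\lambda_2^2,\qquad R_0(\widehat W)=0,\qquad R^{\mathrm h}(\widehat W,r_+^k)=0 .
\end{equation}
We multiply each of them by a power of $g$ large enough to give a polynomial divisible by $g$, and we let $P$ be the sum of the squares of the results. Thus $P=0$ if and only if either $g=0$ or~\eqref{eq:four} holds. The degree of $P$ is bounded in terms of $e$ and $\deg Q$.

\begin{proof}[Proof of Proposition~\ref{prop:scalar}]
Item~3 follows from Lemma~\ref{lem:predict}, because $R_0$ is homogeneous and $R_0(\mathbf1)>0$.

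\myparagraph{From a path to a solution}
Let $s_0s_1\cdots$ be the concatenation of the blocks of a path in $[-1,1]^e$. Choose $X(0)$ so that $W(0)=(s_0,\dots,s_{k-1})$, and make each $[j,j+1]$ a pulse of amplitude $a_j=S_j(k)-s_{j+k}$. By Lemma~\ref{lem:shift}, $W(j)=(s_j,\dots,s_{j+k-1})$, which is valid for every $j$. The function $g$ has a Lipschitz third derivative, since $h$ vanishes to order four at $0$ and $1$. Both $X(j)$ and $a_j$ are fixed affine functions of entries in $[-1,1]$, so $y,\dots,y^{(d)}$ are bounded by a computable $V$.

It remains to check~\eqref{eq:four} where $g\ne0$. There $f=c(t-j)(j+1-t)$ with $c>0$, so $f'''=0$ and $4(f'^2-2ff'')=4c^2=f''^2$. These are the first two equations. The last two follow from Lemma~\ref{lem:predict}.

\myparagraph{A bounded solution consists of pulses and pauses}
Let $y$ be a bounded solution of $P$. On each component of $\{g\ne0\}$, the first equation says that $f$ is a polynomial of degree at most two. If a component were unbounded, then $f$ and $g$ would be constant on it. So $y$ would be a bounded polynomial there, hence a constant, contrary to Item~3. Nor can $g$ vanish on a half-line, where we would have $y^{(k)}=1$.

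On a component $(t_0,t_1)$ with $t_0>0$, the function $f$ vanishes at both ends, so $f=c(t-t_0)(t_1-t)$ with $c>0$. The second equation becomes $4c^2(t_1-t_0)^2=4c^2$. Hence the component is a pulse of nonzero amplitude. After some time, $y$ is therefore an infinite succession of such pulses, separated by pauses of finite, possibly zero, length. By Lemma~\ref{lem:predict} and the last equation, the window at the end of every pulse is valid.

\myparagraph{Pauses are short and integral}
Suppose that a pulse ends at time $t$ and is followed by a pause of length $\delta\ge0$. Write $S=S_t$. By Lemma~\ref{lem:shift}, the windows at the ends of this pulse and of the next one are
\[
 \bigl(S(0),\dots,S(k-1)\bigr)\qquad\text{and}\qquad\bigl(S(\delta+1),\dots,S(\delta+k-1),\,*\bigr),
\]
and both are valid. So $S$ has at least $6L$ zeros among $0,\dots,k-1$, and at least $9L/4$ zeros among the $3L$ points $\delta+k-3L,\dots,\delta+k-1$. If $\delta\notin\Z$ or $\delta\ge3L$, these two sets of points are disjoint. Then $S$ has more than $8L=k$ zeros, although its degree is $k$. Therefore $\delta$ is an integer smaller than $3L$.

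\myparagraph{Gluing the windows}
Each of these valid windows is thus displaced from the preceding one by an integer between $1$ and $3L$, and the two agree on their overlap. Together they form one infinite word. Each overlap has at least $5L$ entries, so all the phases agree, and from some point on the word is a concatenation of blocks. Two consecutive blocks lie entirely in the last window that starts no later than they do. Hence $Q$ vanishes on them, and the blocks form a path.
\end{proof}

\subsection{The pair of matrices}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
We first build a pair with the required stability properties, and then make it Metzler.

\myparagraph{The filter}
For a measurable input $u$ with values in $[-1,1]$, consider
\begin{equation}\label{eq:filter}
 \dot z_i=-z_i+z_{i+1}\quad(i<d),\qquad \dot z_d=-z_d+u .
\end{equation}
The cube $[-1,1]^d$ is invariant. With $y=2^dVz_1$, we have $z_i=(\partial_t+1)^{i-1}y/(2^dV)$ and $u=(\partial_t+1)^dy/(2^dV)$. The vector $z$ is thus an invertible rational linear function of $(y,\dots,y^{(d-1)})$, and we regard $P$ as a polynomial in $z$. A solution of~\eqref{eq:filter} in the cube with $P(z)\equiv0$ gives a bounded solution of $P$. Conversely, a $V$-bounded solution of $P$ gives such a solution of~\eqref{eq:filter}.

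\myparagraph{The monomials}
For a multi-index $\beta$ with $1\le|\beta|\le D$, let $\omega(\beta)=\sum_i(d+1-i)\beta_i$ and $m_\beta=\theta^{\omega(\beta)}z^\beta$, where $\theta>0$ is rational. Put $m_0=1$. Then
\[
 \dot m_\beta=-|\beta|\,m_\beta+\theta\Bigl(\sum_{i<d}\beta_i\,m_{\beta-e_i+e_{i+1}}+\beta_d\,u\,m_{\beta-e_d}\Bigr).
\]
We write this as $\dot m=-\Delta m+N(u)(1,m)$, where $m=(m_\beta)_{\beta\ne0}$, $\Delta=\operatorname{diag}(|\beta|)$, and the matrix $N(u)$ is affine in $u$. We choose $\theta$ so small that every column of $N(u)$ has $\ell^1$ norm at most $1/8$ for $|u|\le1$, and that $|m|_1\le1/4$ on the cube. Write $P(z)=p_0+p\cdot m$, and choose a rational $\eps>0$ with $\eps(|p_0|+|p|_\infty)\le1/8$. We define a linear system in the unknowns $(x_0,x)$ by
\begin{equation}\label{eq:lift}
 \dot x_0=-\eps\,(p_0x_0+p\cdot x),\qquad \dot x=-\Delta x+N(u)(x_0,x).
\end{equation}
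Its matrix $A(u)$ is affine in $u$, so inputs correspond to the signals of the pair $A(\pm1)$.

\myparagraph{Loss cannot be recovered}
Take any input, any solution of~\eqref{eq:lift}, and any solution $z$ of~\eqref{eq:filter} in the cube for the same input. The discrepancy $E=x-x_0m$ satisfies
\[
 \dot x_0=-\eps\bigl(P(z)x_0+p\cdot E\bigr),\qquad \dot E=-\Delta E+N(u)(0,E)-\dot x_0\,m .
\]
Consequently, almost everywhere,
\[
 \tfrac{d}{dt}|x_0|\le-\eps P|x_0|+\tfrac18|E|_1,\qquad
 \tfrac{d}{dt}|E|_1\le-\tfrac78|E|_1+\tfrac14\bigl(\eps P|x_0|+\tfrac18|E|_1\bigr).
\]
Since $0\le\eps P\le1/8$ on the cube, the function $\mathcal V=|x_0|+|E|_1$ satisfies
\begin{equation}\label{eq:lyapunov}
 \dot{\mathcal V}\le-\tfrac34\eps P|x_0|-\tfrac12|E|_1\le-\tfrac12\eps\,P(z)\,\mathcal V .
\end{equation}
As $|m|_1\le1/4$, $\mathcal V$ is within a factor $2$ of $|x_0|+|x|_1$. So the transition matrices of~\eqref{eq:lift} are uniformly bounded.

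Suppose that $P$ has no bounded solution. By Lemma~\ref{lem:relax}, applied to~\eqref{eq:filter} with a constant coordinate added, $\int_0^TP(z)\,dt$ attains its minimum over all inputs and all initial points in the cube. If this minimum were zero for every $T$, a diagonal argument would give a solution with $P(z)\equiv0$ on $[0,\infty)$. It is therefore positive for some $T$, and~\eqref{eq:lyapunov} gives stability.

If $P$ has a $V$-bounded solution, then $(1,m(t))$ solves~\eqref{eq:lift} for the corresponding input, and the pair is marginal. Finally, a constant input $u$ has the solution $z=(u,\dots,u)$, for which $y$ is constant. If $P$ is positive there,~\eqref{eq:lyapunov} shows that $A(u)$ is Hurwitz.

\myparagraph{Positivity}
The cone $\mathcal K=\{|x|_1\le x_0\}$ is generated by the vectors $v=(1,\pm e_\beta)$. Let $G$ be the matrix that has these vectors as columns. For such a $v$ and $u=\pm1$, the vector $A(u)v+|\beta|v$ has first coordinate at least $1-1/8$, and its other coordinates have $\ell^1$ norm at most $1/4$. It lies in $\mathcal K$, so we can compute an expression of it as a nonnegative rational combination of the generators. This gives rational Metzler matrices $M_\pm$ with $GM_\pm=A(\pm1)G$.

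For each signal, $G$ maps solutions $\zeta$ of the new system to solutions of~\eqref{eq:lift}. If $\zeta(0)\ge0$, then $\zeta(t)\ge0$, and $|\zeta(t)|_1$ is the coordinate $x_0$ of $G\zeta(t)$. Nonnegative vectors span the space, so all the upper bounds above pass to $M_\pm$. Moreover $(1,m(0))\in\mathcal K$, so the solution $(1,m(t))$ lifts to one with $|\zeta(t)|_1=1$. The size of $M_\pm$ is $2\binom{d+D}{d}-2$.
\end{proof}

\subsection{Completion of the proof for two modes}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Apply Lemma~\ref{lem:relation}, Proposition~\ref{prop:scalar} and Proposition~\ref{prop:pair} in turn. The number of variables of $P$, and a bound on its degree, are independent of $M$. So is the size $n$. If $M$ halts, then $Q$ has no path, $P$ has no bounded solution, and the pair is stable. Otherwise $Q$ has a path in $[0,1]^e$, $P$ has a $V$-bounded solution, and the pair is marginal. Item~3 of Proposition~\ref{prop:scalar} makes all convex combinations Hurwitz. Membership in $\Sigma_1^0$ is Lemma~\ref{lem:euler}.
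\end{proof}

\section{Dissipative simulation and critical gains}\label{sec:dissipative}

This section is independent of the preceding one, and does not use Hooper's theorem. We fix an effectively open set $O$. Only $O\cap[1,2]$ matters, so we may assume that its intervals have positive endpoints.

\subsection{A counter program with a real parameter}

We use counter programs with one extra instruction, \textsc{exclude}. It blocks the run if a real parameter $\alpha$ lies strictly between $(n_2+1)/(n_1+1)$ and $(n_4+1)/(n_3+1)$, where $n_1,\dots,n_4$ are the first four counters. Otherwise it does nothing. By the universality of counter machines~\cite{Minsky}, some program runs forever through an enumeration of the intervals of $O$ and calls \textsc{exclude} on each. For $\alpha\in[1,2]$, its run is infinite exactly when $\alpha\notin O$.

We code a configuration by a vector $a$, with the number of the instruction in $a_0$ and with $a_i=1/(n_i+1)$. The code $b$ of the successor is characterized by the following equations, together with $b_j=a_j$ for the untouched counters and the appropriate values of $a_0$ and $b_0$.
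\begin{center}
\begin{tabular}{ll}
\toprule
Transition & Equations, with an auxiliary real $h$\\
\midrule
increment of $n_i$ & $b_i(1+a_i)=a_i$\\
test finding $n_i=0$ & $a_i=1$\\
test finding $n_i>0$, and decrement & $1-2a_i=h^2$ and $a_i(1+b_i)=b_i$\\
\textsc{exclude} & $(\alpha a_2-a_1)(\alpha a_4-a_3)=h^2$\\
\bottomrule
\end{tabular}
\end{center}
Let $Q(\alpha,a,b,h)$ be the product, over the transitions, of the sums of squares of their equations. If $a$ codes a configuration, then $Q(\alpha,a,b,h)=0$ for some $h$ exactly when the successor exists and $b$ codes it. In that case $|h|\le2$. Let $a^0$ code the initial configuration, and let $D=\deg Q$.

\subsection{An infinite computation in each period}

The unknowns are Lipschitz functions of time: reals $c,s,\alpha,\chi,e_+,e_-,h$, a complex number $w$, and vectors $a,b$. We abbreviate $r=(1+c)/2$, so that $\dot r=-s/2$ under the first equations. The multipliers $\mu_1,\dots,\mu_4$, scalar or vector as needed, are bounded and measurable. We require, almost everywhere,
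\begin{gather}
 c^2+s^2=1,\quad \dot c=-s,\quad \dot s=c,\qquad \dot\alpha=0,\quad(\alpha-1)(2-\alpha)=\chi^2,\label{eq:clock}\\
 r\dot w=(1-i)\dot r\,w,\qquad e_+^2-e_-^2=(\Im w)^3,\label{eq:spiral}\\
 e_+(r\dot a-\dot ra)=0,\qquad e_-(r\dot b-\dot rb)=0,\label{eq:hold}\\
 r^DQ(\alpha,a/r,b/r,h/r)=\mu_1r^{D-1}(r+\Re w),\qquad a-b=\mu_2(r-\Re w),\label{eq:check}\\
 w-r=\mu_3(1-r),\qquad a-ra^0=\mu_4(1-r).\label{eq:start}
\end{gather}
After separating real and imaginary parts, these equations are polynomial in the unknowns, and jointly affine in their derivatives and the multipliers.

\begin{lemma}[The accelerated run]\label{lem:zeno}
For each $\alpha\in[1,2]\setminus O$, system~\eqref{eq:clock}--\eqref{eq:start} has a $2\pi$-periodic solution with this value of $\alpha$. Its unknowns, their derivatives and its multipliers are bounded independently of $\alpha$. Conversely, every solution on an interval of length at least $3\pi$ has a constant $\alpha\in[1,2]\setminus O$, and no solution on $\R$ is real-analytic.
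\end{lemma}
\begin{proof}
Take a solution on an interval of length at least $3\pi$. By~\eqref{eq:clock}, $\alpha$ is a constant in $[1,2]$, and on some subinterval $[t_0,t_0+\pi]$ the function $r$ decreases from $1$ to $0$. The multipliers are bounded and the unknowns are continuous. So the left side of each equation in~\eqref{eq:check} and~\eqref{eq:start} vanishes wherever the coefficient of its multiplier does. In particular, $w=1$ and $a=a^0$ at time $t_0$.

On $[t_0,t_0+\pi)$, put $\varphi=\log(1/r)$, which increases from $0$ to $\infty$. The first equation of~\eqref{eq:spiral} gives $w=re^{i\varphi}$. Let $\bar a=a/r$ and $\bar b=b/r$. Where $\sin\varphi>0$, we have $e_+\ne0$, and~\eqref{eq:hold} keeps $\bar a$ constant. Where $\sin\varphi<0$, it keeps $\bar b$ constant. By~\eqref{eq:check}, $Q(\alpha,\bar a,\bar b,h/r)=0$ at the odd multiples of $\pi$, and $\bar a=\bar b$ at the even ones. By induction, $\bar a$ codes the $j$-th configuration of the run at $\varphi=2\pi j$. The run is infinite, so $\alpha\notin O$. Also, $\Im w$ changes sign infinitely often before time $t_0+\pi$, which excludes an analytic solution on $\R$.

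Conversely, let $\alpha\in[1,2]\setminus O$. Let $C_j$ be the codes of the run, and $h_j$ the auxiliary values, with $h_{-1}=0$. We define continuous functions $\bar a,\bar b,\bar h$ of $\varphi\ge0$, starting from $C_0,C_0,0$. On $2\pi j+[\pi/4,\pi/2]$, the pair $(\bar b,\bar h)$ moves linearly from $(C_j,h_{j-1})$ to $(C_{j+1},h_j)$. On $2\pi j+[3\pi/2,7\pi/4]$, the vector $\bar a$ moves linearly from $C_j$ to $C_{j+1}$. Elsewhere they are constant. These functions are bounded and Lipschitz, uniformly in $\alpha$.

Take $c=\cos t$, $s=\sin t$ and $\varphi=\log(1/r)$, and set
\[
 (w,a,b,h)=r\,\bigl(e^{i\varphi},\bar a(\varphi),\bar b(\varphi),\bar h(\varphi)\bigr),\qquad e_\pm=\max(\pm\Im w,0)^{3/2},
\]
with the value zero when $r=0$. These functions are Lipschitz in $t$, because the derivative of $rF(\log(1/r))$ with respect to $r$ is $F-F'$. With a suitable constant $\chi$, equations~\eqref{eq:clock}--\eqref{eq:hold} hold. The others hold with
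\[
 \mu_1=\frac{Q(\alpha,\bar a,\bar b,\bar h)}{1+\cos\varphi},\quad
 \mu_2=\frac{\bar a-\bar b}{1-\cos\varphi},\quad
 \mu_3=\frac{r(e^{i\varphi}-1)}{1-r},\quad
 \mu_4=\frac{r(\bar a-a^0)}{1-r}.
\]
The numerator of $\mu_1$ vanishes where $\cos\varphi\le0$. That of $\mu_2$ vanishes within $\pi/4$ of $2\pi\Z$, and that of $\mu_4$ vanishes for $\varphi\le3\pi/2$. Finally $|\mu_3|\le r\log(1/r)/(1-r)\le1$. So all multipliers are uniformly bounded.
\end{proof}

\subsection{Constraints as dissipation}

\begin{proof}[Proof of Proposition~\ref{prop:lossless}]
Let $z\in\R^q$ collect the real unknowns of~\eqref{eq:clock}--\eqref{eq:start}, with $z_1=\alpha$. Write $v=\dot z$, and let $\mu$ collect the multipliers. For some $D'\ge1$, the equations have the form
\[
 \sum_{|\beta|\le D'}c_{l\beta}(v,\mu)\,z^\beta=0,
\]
where the $c_{l\beta}$ are rational affine functions.

Let $x=(x_\beta)_{|\beta|\le D'}$. The input $u$ consists of vectors $\zeta,v\in\R^q$, the multipliers $\mu$, a real $\varrho$, and the free entries of a skew-symmetric matrix $K$. We list $u_1=\zeta_1$ first. Consider the constraints
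\begin{equation}\label{eq:constraints}
 \begin{gathered}
 x_{\beta+e_j}=\zeta_jx_\beta\quad(|\beta|<D'),\qquad
 \sum_\beta c_{l\beta}(v,\mu)\,x_\beta=0,\\
 (Kx)_0=\varrho x_0,\qquad (Kx)_{e_j}=\varrho x_{e_j}+v_jx_0 .
 \end{gathered}
\end{equation}
Together they read $C(u)x=0$, where $C(u)$ is a rational matrix, affine in $u$. With one coordinate of a new vector $x'$ for each constraint, we put
\[
 X=\begin{pmatrix}x\\x'\end{pmatrix},\qquad
 A_0+\sum_ju_jA_j=\begin{pmatrix}K&-C(u)^\top\\C(u)&-I\end{pmatrix}.
\]
These matrices have the required symmetries, and $\frac{d}{dt}|X|^2=-2|x'|^2$. So the solutions of constant norm are exactly those with $x'\equiv0$, that is, with $\dot x=Kx$ and $C(u)x=0$ almost everywhere.

Consider such a solution, nonzero, for a bounded input. The first constraints give $x_\beta=\zeta^\beta x_0$ almost everywhere. Since $\zeta$ is bounded and $|x|$ is a nonzero constant, the continuous function $x_0$ is bounded away from zero. Hence $z_j=x_{e_j}/x_0$ is Lipschitz and equals $\zeta_j$ almost everywhere. The second line of~\eqref{eq:constraints} gives $\dot z=v$, and the remaining constraints, divided by $x_0$, are~\eqref{eq:clock}--\eqref{eq:start}. As $10>3\pi$, Lemma~\ref{lem:zeno} proves Item~2.

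If the matrix of a constant input were not Hurwitz, it would have an eigenvalue on the imaginary axis, since it is dissipative. This would give a periodic or constant nonzero solution, whose nonincreasing norm is constant. The corresponding $z$ would be analytic on $\R$, contrary to Lemma~\ref{lem:zeno}. This proves Item~3.

For Item~1, take the periodic solution $z$ of the lemma, and let $x$ be the vector $(z^\beta)_\beta$ divided by its norm. Put
\[
 \zeta=z,\qquad v=\dot z,\qquad \varrho=\dot x_0/x_0,\qquad K=\dot xx^\top-x\dot x^\top .
\]
Then $\dot x=Kx$, and~\eqref{eq:constraints} holds. All inputs are bounded by an integer independent of $\alpha$. Multiplying $A_2,\dots,A_p$ by this integer gives $|u_j|\le1$ for $j\ge2$, and does not affect the other two items.
\end{proof}

\subsection{Completion of the dissipative proofs}

For a dissipative family, Lemma~\ref{lem:relax} shows that the supremum of $\|\Phi(10,0)\|$ over all signals is attained. It equals one exactly when some nonzero solution has constant norm on $[0,10]$. If it is smaller than one, the family is stable.

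\begin{proof}[Proof of Theorem~\ref{thm:dissipative}]
Take $B=A_1$, and let the $B_i$ be the matrices $A_0\pm A_2\pm\dots\pm A_p$ of Proposition~\ref{prop:lossless}. The signals of $\cA_\alpha$ are given by the inputs with $u_1\equiv\alpha$ and $|u_j|\le1$ for $j\ge2$. The three items of the proposition and the preceding remark give the stated properties.

For completeness of the decision problem, let $O$ be the union of the intervals of center $\alpha_j=1+2^{-j}$ and radius $2^{-j-2}$, over the indices $j$ of halting machines. Then $\cA_{\alpha_j}$ is stable exactly when machine $j$ halts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gain}]
The signals of~\eqref{eq:gain} are those of the family $\{A_0+\kappa(\pm A_1\pm\dots\pm A_p)\}$. By Lemma~\ref{lem:euler}, the rationals $\kappa$ for which it is stable can be enumerated. They include all small positive rationals, since $A_0$ is Hurwitz. So a finite critical gain is positive and lower semicomputable.

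Conversely, let $\Omega$ be such a number. Multiplying $A_1,\dots,A_p$ by a positive rational divides the critical gain by it, so we may assume $1<\Omega<2$. The set $O=(1/2,\Omega)$ is effectively open, and $[1,2]\setminus O=[\Omega,2]$. Take the matrices of Proposition~\ref{prop:lossless}, where $A_0$ is Hurwitz by Item~3. If $\kappa\ge\Omega$, Item~1 with $\alpha=\Omega$ gives the periodic solution. If $\kappa<\Omega$, Item~2 excludes a solution of constant nonzero norm on $[0,10]$, so the system is stable.
\end{proof}

\section{Discussion and open directions}\label{sec:discussion}

We have shown that a linear field with one bounded measurable gain is enough to make stability undecidable. Polyhedral and polynomial Lyapunov functions remain complete methods for proving stability. What fails is any rule for abandoning the search, since a family without a small certificate may still be stable.

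\myparagraph{Why the argument needs continuous time}
Our loss-free signals use interior points of the convex hull, and the equations determine these points as nonlinear functions of the state. This is possible because the generator~\eqref{eq:lift} is affine in the input, whatever the degree of the monomials. In discrete time the same monomials evolve by matrices that are polynomial in the input, and a finite family supplies only finitely many of these matrices. Lemma~\ref{lem:euler} does reduce stability of the flow to inequalities $\rho<1$ for Euler schemes, but only with an existential quantifier on the step. By Corollary~\ref{cor:bounds}, that quantifier has no computable bound. The decidability of $\rho<1$ therefore remains open.

\myparagraph{Extensions that require additional arguments}
The difference $M_+-M_-$ has high rank, because the input acts on every monomial that contains $z_d$. The classical problem of Lur'e, with one scalar nonlinearity in a sector, corresponds to a difference of rank one, and our construction does not reach it. We also do not know whether two modes suffice in the dissipative case, or whether one gain suffices for a noncomputable margin. Finally, planar pairs are understood and our dimension is enormous. The least dimension in which stability becomes undecidable is unknown.

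\begin{thebibliography}{99}\small

\bibitem{AJ} A.~A. Ahmadi and R.~M. Jungers. Lower bounds on complexity of Lyapunov functions for switched linear systems. \emph{Nonlinear Analysis: Hybrid Systems}, 21:118--129, 2016.

\bibitem{AM} E.~Asarin and O.~Maler. Achilles and the Tortoise climbing up the arithmetical hierarchy. \emph{Journal of Computer and System Sciences}, 57:389--398, 1998.

\bibitem{BBM} M.~Balde, U.~Boscain, and P.~Mason. A note on stability conditions for planar switched systems. \emph{International Journal of Control}, 82:1882--1888, 2009.

\bibitem{BJN} M.~Balde, P.~Jouan, and S.~Naciri. Stability of uniformly bounded switched systems and observability. \emph{Acta Applicandae Mathematicae}, 144:55--75, 2016.

\bibitem{BBKPT} V.~D. Blondel, O.~Bournez, P.~Koiran, C.~H. Papadimitriou, and J.~N. Tsitsiklis. Deciding stability and mortality of piecewise affine dynamical systems. \emph{Theoretical Computer Science}, 255:687--696, 2001.

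\bibitem{BC} V.~D. Blondel and V.~Canterini. Undecidable problems for probabilistic automata of fixed dimension. \emph{Theory of Computing Systems}, 36:231--245, 2003.

\bibitem{BT} V.~D. Blondel and J.~N. Tsitsiklis. The boundedness of all products of a pair of matrices is undecidable. \emph{Systems \& Control Letters}, 41:135--140, 2000.

\bibitem{Boscain} U.~Boscain. Stability of planar switched systems: the linear single input case. \emph{SIAM Journal on Control and Optimization}, 41:89--112, 2002.

\bibitem{Bournez} O.~Bournez. One polynomial field for every Euler step and the flow: polynomial dynamics for P and PSPACE. arXiv:2610.40025, 2026.

\bibitem{Brockett} R.~W. Brockett. Volterra series and geometric control theory. \emph{Automatica}, 12:167--176, 1976.

\bibitem{Duffin} R.~J. Duffin. Rubel's universal differential equation. \emph{Proceedings of the National Academy of Sciences}, 78:4661--4662, 1981.

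\bibitem{FMC} L.~Fainshil, M.~Margaliot, and P.~Chigansky. On the stability of positive linear switched systems under arbitrary switching laws. \emph{IEEE Transactions on Automatic Control}, 54:897--899, 2009.

\bibitem{GO} L.~Gurvits and A.~Olshevsky. On the NP-hardness of checking matrix polytope stability and continuous-time switching stability. \emph{IEEE Transactions on Automatic Control}, 54:337--341, 2009.

\bibitem{GSM} L.~Gurvits, R.~Shorten, and O.~Mason. On the stability of switched positive linear systems. \emph{IEEE Transactions on Automatic Control}, 52:1099--1103, 2007.

\bibitem{Hooper} P.~K. Hooper. The undecidability of the Turing machine immortality problem. \emph{Journal of Symbolic Logic}, 31:219--234, 1966.

\bibitem{Jungers} R.~M. Jungers. \emph{The Joint Spectral Radius: Theory and Applications}. Springer, 2009.

\bibitem{KO} J.~Kari and N.~Ollinger. Periodicity and immortality in reversible computing. In \emph{MFCS 2008}, LNCS 5162, pages 419--430. Springer, 2008.

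\bibitem{Korda} M.~Korda. Lyapunov stability of polynomial vector fields is undecidable. arXiv:2609.22058, 2026.

\bibitem{LM} D.~Liberzon and A.~S. Morse. Basic problems in stability and design of switched systems. \emph{IEEE Control Systems Magazine}, 19(5):59--70, 1999.

\bibitem{MBC} P.~Mason, U.~Boscain, and Y.~Chitour. Common polynomial Lyapunov functions for linear switched systems. \emph{SIAM Journal on Control and Optimization}, 45:226--245, 2006.

\bibitem{Minsky} M.~L. Minsky. \emph{Computation: Finite and Infinite Machines}. Prentice-Hall, 1967.

\bibitem{MP} A.~P. Molchanov and Ye.~S. Pyatnitskiy. Criteria of asymptotic stability of differential and difference inclusions encountered in control theory. \emph{Systems \& Control Letters}, 13:59--64, 1989.

\bibitem{Moore} C.~Moore. Generalized shifts: unpredictability and undecidability in dynamical systems. \emph{Nonlinearity}, 4:199--230, 1991.

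\bibitem{Rubel} L.~A. Rubel. A universal differential equation. \emph{Bulletin of the American Mathematical Society}, 4:345--349, 1981.

\bibitem{SLL} I.~O. Shevchenko, J.~Liu, and X.~Liu. Global asymptotic stability of homogeneous polynomial vector fields is undecidable. arXiv:2610.12434, 2026.

\bibitem{Survey} R.~Shorten, F.~Wirth, O.~Mason, K.~Wulff, and C.~King. Stability criteria for switched and hybrid systems. \emph{SIAM Review}, 49:545--592, 2007.

\end{thebibliography}
\end{document}
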